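\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\Per}{\operatorname{Per}}

\title{Isoperimetric inequalities for the heat content of convex polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that there is an integer $N_0$ such that, for every $N\ge N_0$ and every time $t>0$, the regular $N$-gon uniquely maximises the heat content among convex polygons of given area with at most $N$ sides. For every $N\ge3$ and $0<s<1$, we prove that it uniquely minimises the fractional $s$-perimeter, a weighted time integral of the heat loss, in the same class.
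\end{abstract}
\maketitle

\section{Introduction}

Let $P\subset\R^2$ be an open, bounded polygon of area $|P|$. Give $P$ initial temperature $1$ and its complement initial temperature $0$, and let the heat flow in $\R^2$. The heat content of $P$ at time $t$ is
\[
H_P(t):=\int_P\int_P\frac{e^{-|x-y|^2/4t}}{4\pi t}\,dx\,dy .
\]
If instead the heat flows from a set $S$ inside a polygonal region $W$ with Neumann (reflecting) edges, we write $H_{W,S}(t)$. By the Riesz rearrangement inequality, the disc retains the most heat among all sets of given area. We are interested in which polygon with $N$ sides retains the most heat. Throughout, $P_N$ denotes the regular $N$-gon of area $|P|$.

In \cite{vdBG}, van den Berg and Gittins show that
\[
H_P(t)=|P|-\pi^{-1/2}L(\partial P)\,t^{1/2}+a_Pt+O(e^{-c_P/t}),\qquad t\downarrow0,
\]
where $L(\partial P)$ is the perimeter and $a_P$ is determined by the angles. The Dirichlet analogue is in \cite{vdBS}, and Farrington and Gittins \cite{FG} obtain the analogue for $H_{W,S}$. The expansion shows that $P_N$ beats a given competitor for a short time, which depends on the competitor.

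In \cite{BCT}, Bonacini, Cristoferi and Topaloglu consider general decreasing radial kernels, with the Riesz kernels as the prototype. They prove that $P_N$ is optimal for $N=3,4$ and conjecture the same for all $N$. For $N\ge5$, Steiner symmetrisation is no longer available, since it creates new sides.

In \cite{BBF24}, Bogosel, Bucur and Fragal\`a confirm the conjecture for the kernels $-|x|^2$ and $-|x|^4$ and for indicator functions of small discs. They also disprove it, for every even $N\ge6$, for indicator functions of certain larger discs. So the answer depends on the kernel. Their Problem (C) asks whether $H_P(t)\le H_{P_N}(t)$ for every $t>0$. Their Problems (B) and (E) concern power kernels and the fractional perimeter.

There has been recent progress on the corresponding elliptic problems. Solynin and Zalgaller \cite{SZ} treated logarithmic capacity. The P\'olya--Szeg\H{o} conjecture for the first Dirichlet eigenvalue was proved for convex polygons with many sides in \cite{CGHL}. It was then proved in general, as was its analogue for torsion, in \cite{W,BBF26,Li}. These results concern a single boundary value problem, and do not give inequalities for $H_P(t)$.

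Our first main result answers Problem (C) for convex polygons with many sides. The threshold does not depend on $t$.

\begin{thm}\label{thm:heat}
There is an absolute constant $N_0$ such that if $N\ge N_0$ and $P$ is a convex polygon with at most $N$ sides, then
\[
H_P(t)\le H_{P_N}(t)\qquad\text{for all }t>0 .
\]
If equality holds for some $t>0$, then $P$ is congruent to $P_N$.
\end{thm}

\begin{cor}
Let $N\ge N_0$ and $-2<k<2$. Among convex polygons of given area with at most $N$ sides, $P_N$ uniquely minimises $\int_P\int_Pk^{-1}|x-y|^k\,dx\,dy$, where the integrand means $\log|x-y|$ if $k=0$. In particular, $P_N$ maximises every Riesz energy.
\end{cor}

\begin{proof}
The function $k^{-1}(r^k-1)$ is a positive multiple of $\int_0^\infty t^{k/2-1}(e^{-1/4t}-e^{-r^2/4t})\,dt$. So the difference of the two energies is a positive multiple of $\int_0^\infty t^{k/2}(H_{P_N}(t)-H_P(t))\,dt$.
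\end{proof}

For $0<s<1$, the fractional perimeter of $P$ is
\begin{equation}\label{eq:per}
\Per_s(P):=\int_P\int_{\R^2\setminus P}\frac{dx\,dy}{|x-y|^{2+s}}
=\frac{\pi}{2^s\Gamma(1+s/2)}\int_0^\infty\frac{|P|-H_P(t)}{t^{1+s/2}}\,dt .
\end{equation}
For this quantity we need no restriction on the number of sides.

\begin{thm}\label{thm:frac}
Let $N\ge3$ and $0<s<1$. If $P$ is a convex polygon with at most $N$ sides, then $\Per_s(P)\ge\Per_s(P_N)$, with equality only if $P$ is congruent to $P_N$.
\end{thm}

\begin{rem}
Both proofs use convexity, and we do not compute $N_0$. Problem (C) remains open for $5\le N<N_0$, and both questions remain open for non-convex polygons with $N\ge5$.
\end{rem}

\textbf{Outline of the paper:} In Section 2 we reduce Theorem \ref{thm:heat} to a model problem for weighted points on a circle, and to a comparison with that model. Section 3 solves the model problem by making quantitative, on the circle, the linear programming method of Cohn and Kumar \cite{CK}. Section 4 proves the comparison by extending to complex polygons an expansion about the disc of the kind used in \cite{FFMMM}. In Section 5 we reduce Theorem \ref{thm:frac} to heat flow in cells with reflecting edges. This scheme (a partition, a comparison of each cell with a triangle, and convexity in the angle) comes from \cite{SZ,BBFloc,BBF26,W}. Here the heat crosses $\partial P$, and the two analytic steps need different proofs. They are given in Sections 6 and 7. The appendix evaluates some constants.

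\section{Proof of Theorem \ref{thm:heat}}

By scaling we may assume that $|P|=\pi$. In Sections 2--4, $N$ is large, $C$ and $c$ denote positive constants independent of $t$, $N$ and $P$, and $\asymp$ means comparable up to such constants. Let $B$ be the unit disc, and set
\[
\D(P):=H_B(t)-H_P(t),\quad K:=\max\{1,t^{-1/2}\},\quad M:=\min\{K,N\},\quad\omega:=\min\{t^{1/2},t^{-2}\}.
\]

Given an origin in $P$, write $P=\{r<R(\phi)\}$ in polar coordinates. Define $w$ by $1/R=a(1+w)$, where $a$ is constant and $\int_0^{2\pi}w=0$. Along each side, $1/R$ is a linear combination of $\cos\phi$ and $\sin\phi$. By convexity its derivative jumps upwards at each vertex. Hence
\begin{equation}\label{eq:nu}
w''+w+1=2\pi\nu,\qquad\nu=\sum_{j=1}^Nm_j\delta_{\phi_j},\qquad m_j\ge0,\quad\sum_jm_j=1 .
\end{equation}
Here the $\phi_j$ increase, $\phi_{j+N}=\phi_j+2\pi$, and we add atoms of zero mass if $P$ has fewer than $N$ vertices. With $\hat w_n=\frac1{2\pi}\int we^{-in\phi}d\phi$ and $\hat\nu_n=\int e^{-in\phi}d\nu$, we have $\hat\nu_n=(1-n^2)\hat w_n$ for $n\ne0$. For $P_N$, centred at the origin, $\nu$ is the uniform measure $\nu_N$ on $N$ equally spaced points, and $\|w\|_\infty\le CN^{-2}$.

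Our model for $\D(P)$ is the quadratic form
\begin{equation}\label{eq:Q}
Q(w):=\sum_{|n|\ge2}\mu_n|\hat w_n|^2,\qquad
\mu_n:=\frac1{2t}\int_{-\pi}^{\pi}(\cos\theta-\cos n\theta)\,e^{-(1-\cos\theta)/2t}\,d\theta .
\end{equation}
Let $Q_N=\sum_{j\ne0}\mu_{jN}(j^2N^2-1)^{-2}$ be its value for $P_N$. Lemma \ref{lem:mu} gives
\begin{equation}\label{eq:size}
\mu_n\asymp\omega\min\{n^2,K^2\}\quad(|n|\ge2),\qquad\text{and hence}\qquad Q_N\asymp\omega M^2N^{-4}.
\end{equation}
We measure the excess in the model by
\[
X:=Q(w)-Q_N,\qquad Y:=NX/Q_N .
\]

If $P$ has $N$ vertices, define $\ell_j$ and $\eta_j$ by
\[
\phi_{j+1}-\phi_j=\frac{2\pi\ell_j}N,\qquad 1+\eta_j=\frac{1+w(\phi_j)}{N^{-1}\sum_i(1+w(\phi_i))} .
\]
Then $\zeta:=(\ell_j-1,\eta_j)_{j=1}^N$ is a pair of sequences with zero sum, and $\zeta=0$ only if $P$ is regular. On such pairs we use the norm
\[
\|\zeta\|^2:=\sum_j|\ell_j-1|^2+N^4\sum_j|\eta_{j+1}-\eta_j|^2+N^4M^{-2}\sum_j|\eta_j|^2 .
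\]
The theorem rests on the next two propositions.

\begin{prop}\label{prop:model}
Suppose that $\hat w_{\pm1}=0$.
\begin{enumerate}
\item[(i)] We have $\sum_{2\le|n|\le N/16}\mu_n|\hat w_n|^2\le CX$. In particular $X\ge0$.
\item[(ii)] If $Y\le c$, then $P$ has exactly $N$ vertices and $\|\zeta\|^2\le CY$.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:comp}
\leavevmode
\begin{enumerate}
\item[(i)] For each $\delta>0$ there is $\delta'>0$, depending only on $\delta$, such that if $\D(P)\le\delta'\omega$, then the origin can be chosen so that $\hat w_{\pm1}=0$ and $\|w\|_\infty\le\delta$.
\item[(ii)] If $\hat w_{\pm1}=0$ and $\|w\|_\infty\le c$, then $|\D(P)-Q(w)|\le C\|w\|_\infty Q(w)$.
\item[(iii)] If $P$ has $N$ vertices and $\|\zeta\|\le c$, then $|\D(P)-\D(P_N)-X|\le CN^{-3/2}Q_N\|\zeta\|^2$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:heat}]
Suppose that $\D(P)\le\D(P_N)$. By Proposition \ref{prop:comp}(ii),
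\[
\D(P_N)\le(1+CN^{-2})Q_N\le C\omega N^{-2}.
\]
By part (i) we may therefore choose the origin so that $\hat w_{\pm1}=0$ and $\varepsilon:=\|w\|_\infty+N^{-2}$ is small. Part (ii) then gives $X\le C\varepsilon Q_N$ and $Q(w)\le2Q_N$. From Proposition \ref{prop:model}(i), \eqref{eq:size} and $|\hat\nu_n|\le1$, we obtain
\[
\sum_{|n|\le N/16}n^2|\hat w_n|^2\le C\varepsilon N^{-2},\qquad
\sum_{|n|>N/16}|\hat w_n|^2\le CN^{-4},\qquad|\hat w_n|\le Cn^{-2}.
\]
Split $\sum|\hat w_n|$ at $N/16$ and at $N^{4/3}$, and apply the Cauchy--Schwarz inequality to the first two parts. This gives $\varepsilon\le CN^{-1}\varepsilon^{1/2}+CN^{-4/3}$. Thus $\varepsilon\le CN^{-4/3}$ and $Y\le CN^{-1/3}$.

Propositions \ref{prop:model}(ii) and \ref{prop:comp}(iii) now apply, and
\[
0\ge\D(P)-\D(P_N)\ge X-CN^{-3/2}Q_NY=(1-CN^{-1/2})X .
\]
Hence $X=0$, and so $\zeta=0$.
\end{proof}

\section{Model computations on the circle}

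We first write $Q$ as a positive combination of heat kernel energies of $\nu$ on the circle.

\begin{lemma}\label{lem:mu}
The estimates \eqref{eq:size} hold. There is a concave, non-decreasing function $\varpi$ on $[0,\infty)$, with $\varpi(0)=0$, such that for $n\ge2$,
\[
\frac{\mu_n}{(n^2-1)^2}=\int_0^\infty\varpi(\sigma)e^{-\sigma(n^2-1)}\,d\sigma,\qquad\varpi(n^{-2})\ge\frac{\mu_n}{n^2}.
\]
\end{lemma}

\begin{proof}
In terms of modified Bessel functions, $\mu_n=\pi t^{-1}e^{-\kappa}(I_1(\kappa)-I_n(\kappa))$ with $\kappa=1/2t$. Hartman and Watson \cite{HW} proved that, for each $\kappa>0$, there is a finite positive measure on $(0,\infty)$ whose Laplace transform at $n^2$ is $I_n(\kappa)$ for all $n$. So, for some finite positive measure $\gamma$,
\[
\mu_n=\int\big(1-e^{-(n^2-1)\tau}\big)\,d\gamma(\tau).
\]
The function $\varpi(\sigma):=\int\min\{\sigma,\tau\}\,d\gamma(\tau)$ has the stated properties.

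This formula also shows that $\mu_n$ is positive and increasing, and that $\mu_n/(n^2-1)$ is decreasing. So it suffices to prove the lower bound in \eqref{eq:size} for $n=\lfloor K\rfloor+1$. For this $n$, formula \eqref{eq:Q} gives $t^{1/2}\mu_n\to\frac12\int_\R(1-\cos y)e^{-y^2/4}dy$ as $t\downarrow0$, and $t^2\mu_n\to\pi/4$ as $t\to\infty$. On compact intervals of $t$ the bound follows from positivity and continuity. For the upper bound, replace $\cos\theta-\cos n\theta$ in \eqref{eq:Q} by $\min\{2,n^2\theta^2\}$ if $t<1$, and subtract $1$ from the exponential if $t\ge1$.
\end{proof}

For a function $V$ on the circle, let
\[
\Delta[V]:=\iint V(\phi-\psi)\,d\nu\,d\nu-\iint V(\phi-\psi)\,d\nu_N\,d\nu_N .
\]
Let $x_1\le\dots\le x_{N-1}$ be the numbers $\cos(2\pi j/N)$, $0<j<N$, with multiplicity. The next lemma is the argument of \cite{CK}, with weights.

\begin{lemma}\label{lem:CK}
Let $V(\theta)=g(\cos\theta)$, where $g$ and all its derivatives are non-negative on $[-1,1]$. Let $p$ be the Hermite interpolant of $g$ at $x_1,\dots,x_{N-1}$, and $f(\theta)=p(\cos\theta)$. Then $f\le V$, $\hat f_n\ge0$ for all $n$, and
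\begin{equation}\label{eq:LP}
\Delta[V]=\sum_{n\ne0}\hat f_n|\hat\nu_n|^2+(V-f)(0)\sum_j\Big(m_j-\frac1N\Big)^2+\sum_{i\ne j}m_im_j(V-f)(\phi_i-\phi_j).
\end{equation}
\end{lemma}

\begin{proof}
The identity holds because $f$ has degree less than $N$ and agrees with $V$ at $2\pi j/N$ for $0<j<N$. All divided differences of $g$ are non-negative, and $\prod_{j<N}(\cos\theta-x_j)$ is a positive multiple of $\sin^2(N\theta/2)/\sin^2(\theta/2)$. Newton's formula therefore shows that $f\le V$, and that $f$ is a non-negative combination of the products $\prod_{j\le i}(\cos\theta-x_j)$.

For $0\le n<N$ with $N-n$ odd, the $q$-binomial theorem gives
\[
\Pi_n(\theta):=\prod_{l=1}^n2\cos\Big(\frac\theta2+\frac{\pi(2l-n-1)}{2N}\Big)
=\sum_{k=0}^ne^{i(k-n/2)\theta}\prod_{l=1}^k\frac{\sin(\pi(n-l+1)/N)}{\sin(\pi l/N)},
\]
and these coefficients are positive. Each non-constant product above is a positive multiple of some $\Pi_n^2$ or $\Pi_n\Pi_{n+2}$. Hence $\hat f_n\ge0$.
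\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:model}(i)]
Let $\vartheta_\sigma(\theta)=\sum_ne^{-\sigma n^2}e^{in\theta}$. By Jacobi's triple product, $\vartheta_\sigma$ is a product of positive, increasing, affine functions of $\cos\theta$. So Lemma \ref{lem:CK} gives $\Delta[\vartheta_\sigma]\ge0$. Since $\hat\nu_{\pm1}=0$, Lemma \ref{lem:mu} gives
\[
X=\int_0^\infty\varpi(\sigma)e^\sigma\Delta[\vartheta_\sigma]\,d\sigma .
\]
To obtain explicit remainders we pass to the Poisson kernel
\[
V_b(\theta):=\sum_ne^{-b|n|}e^{in\theta}=\frac{\sinh b}{\cosh b-\cos\theta}=\int_0^\infty\frac{be^{-b^2/4\sigma}}{2\sqrt\pi\,\sigma^{3/2}}\,\vartheta_\sigma(\theta)\,d\sigma .
\]
By concavity, $\varpi(b^2)\le\varpi(\sigma)\max\{1,b^2/\sigma\}$. Tonelli's theorem then gives
\begin{equation}\label{eq:poisson}
\int_0^\infty b\,\varpi(b^2)\,\Delta[V_b]\,db\le CX .
\end{equation}
Lemma \ref{lem:CK} applies to $V_b$, and the interpolation error is
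\begin{equation}\label{eq:err}
(V_b-f)(\theta)=V_b(\theta)\,\frac{\sin^2(N\theta/2)}{\sin^2(\theta/2)}\,\frac{\sinh^2(b/2)}{\sinh^2(Nb/2)} .
\end{equation}
For $8/N\le b\le1$ this is at most $V_b/10$. Thus $\hat f_n\ge e^{-1}-\frac1{10}>\frac14$ when $|n|\le1/b$, and
\begin{equation}\label{eq:low}
\Delta[V_b]\ge\frac14\sum_{0<|n|\le1/b}|\hat\nu_n|^2 .
\end{equation}
Insert this in \eqref{eq:poisson}. For $2\le n\le N/16$, the coefficient of $|\hat\nu_{\pm n}|^2$ is at least $\frac14\int_{1/2n}^{1/n}b\,\varpi(b^2)\,db\ge c\mu_nn^{-4}$. This proves (i).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:model}(ii)]
By \eqref{eq:poisson} and Lemma \ref{lem:mu}, there is $b\in[8/N,16/N]$ with $N\Delta[V_b]\le CY$. For this $b$, \eqref{eq:err} gives $(V_b-f)(2\pi\ell/N)\ge cN(\ell-1)^2$ for $0\le\ell\le3/2$. The second term of \eqref{eq:LP} now yields the first estimate in
\begin{equation}\label{eq:three}
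\sum_j(Nm_j-1)^2\le CY,\qquad\sum_{\ell_j\le3/2}(\ell_j-1)^2\le CY,\qquad\sum_{0<|n|\le N/16}|\hat\nu_n|\le CY^{1/2}.
\end{equation}
In particular every $m_j\ge1/2N$, so $P$ has $N$ vertices. The second estimate then follows from the last term of \eqref{eq:LP}, and the third from \eqref{eq:low}.

Suppose that some $\ell_j>3/2$. Let $T$ be the Fej\'er kernel of mean $1$ and degree $\lfloor\gamma N\rfloor$, centred at the midpoint of $[\phi_j,\phi_{j+1}]$, where $\gamma\le1/16$ is a small absolute constant. By \eqref{eq:three}, $\int T\,d\nu\ge1-CY^{1/2}$. The arcs of length $2\pi(1-CY^{1/2})/N$ centred at the atoms are disjoint. They miss an arc of length $\pi/N$ on which $T\ge c\gamma N$. The midpoint rule on these arcs, with Bernstein's inequality $\int|T''|\le2\pi\gamma^2N^2$, gives
\[
\int T\,d\nu\le(1+CY^{1/2})(1-c\gamma+C\gamma^2).
\]
This is a contradiction if $\gamma$, and then $Y$, are small enough. Hence $\sum_j(\ell_j-1)^2\le CY$.

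It remains to estimate the $\eta_j$. Fix a smooth even function $\psi$, supported in $[-\frac1{16},\frac1{16}]$ and equal to $1$ near $0$. Write $w=w^\flat+w^\sharp$, where $\hat w^\flat_n=\psi(n/N)\hat w_n$. By (i) and \eqref{eq:size},
\[
\|w^\flat\|_2^2\le CYM^2N^{-5},\qquad\|(w^\flat)'\|_2^2\le CYN^{-3}.
\]
Since all the gaps are comparable to $1/N$, it follows that
\begin{equation}\label{eq:flat}
\sum_j|w^\flat(\phi_{j+1})-w^\flat(\phi_j)|^2\le CYN^{-4},\qquad\sum_j|w^\flat(\phi_j)|^2\le CYM^2N^{-4}.
\end{equation}
By Poisson summation,
\[
N^2w^\sharp(\phi_j)=\sum_{k\in\mathbb Z}Nm_{j+k}\,G\big(N(\phi_{j+k}-\phi_j)\big),\qquad
G(y):=\int_\R\frac{1-\psi(\xi)}{N^{-2}-\xi^2}\,e^{i\xi y}\,d\xi .
\]
The multiplier differs from $-(1+\xi^2)^{-1}$ by a symbol of order $-4$, uniformly in $N$. So $G$ is Lipschitz and $|G|+|G'|\le C(1+|y|)^{-4}$. For each $k$, the sequence $N(\phi_{j+k}-\phi_j)-2\pi k$, $1\le j\le N$, has Euclidean norm at most $C|k|Y^{1/2}$. Minkowski's inequality gives
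\begin{equation}\label{eq:sharp}
\sum_j\Big|N^2w^\sharp(\phi_j)-\sum_kG(2\pi k)\Big|^2\le CY .
\end{equation}
Up to a factor close to $1$, $(\eta_j)$ is the sequence $(w(\phi_j))$ minus its mean. So \eqref{eq:flat} and \eqref{eq:sharp} give $\|\zeta\|^2\le CY$.
\end{proof}

\section{Comparisons with the model on the circle}

\begin{proof}[Proof of Proposition \ref{prop:comp}(i)]
Let $\Omega_i$ be convex sets of area $\pi$, and let $t_i$ be times for which $\D(\Omega_i)/\omega\to0$. We claim that $\operatorname{diam}\Omega_i\to2$. Suppose instead that $\operatorname{diam}\Omega_i\ge d>2$ along a subsequence.

Slide the chords in a fixed direction linearly to their positions in the Steiner symmetral. This deforms a convex set continuously through convex sets. It does not decrease the heat content, since the interaction of two parallel chords increases as their midpoints approach each other. A suitable sequence of such deformations converges to a disc. We may therefore assume that $\operatorname{diam}\Omega_i=d$. After translating and passing to a subsequence, $\Omega_i$ converges to a convex set $\Omega$ which is not a disc, and $t_i\to t_*\in[0,\infty]$.

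If $0<t_*<\infty$, then $H_\Omega(t_*)=H_B(t_*)$, contrary to the strict Riesz inequality \cite[Thm.~3.9]{LL}. If $t_*=\infty$, then $16\pi\D(\Omega_i)/\omega$ tends to $\int_\Omega\int_\Omega|x-y|^2-\int_B\int_B|x-y|^2$, which is positive. Finally, let $t_*=0$. For convex $A$, the function $r\mapsto|A\setminus(A+rz)|$ is concave on $[0,\infty)$. So $t^{-1/2}(|A|-H_A(t))$ increases to $\pi^{-1/2}L(\partial A)$ as $t\downarrow0$. Hence $\liminf\D(\Omega_i)/\omega\ge\pi^{-1/2}(L(\partial\Omega)-2\pi)>0$. This proves the claim.

By the equality case of the isodiametric inequality, a translate of $P$ is thus as close as we wish to $B$ in the Hausdorff metric when $\delta'$ is small. Let $R_z$ be the radial function of $P$ about $z$. The function $z\mapsto\int\log R_z\,d\phi$ has gradient
\[
-2\int_{\R^2\setminus P}\frac{x-z}{|x-z|^4}\,dx=-2\int_0^{2\pi}\frac{(\cos\phi,\sin\phi)}{R_z(\phi)}\,d\phi .
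\]
On $|z|\le1/2$ it is uniformly close to the corresponding function for $B$, which is $\pi\log(1-|z|^2)$. So it has a local maximum near $0$, and we take that point as the origin.
\end{proof}

For the other two parts we need a formula for $\D$ that makes sense for complex data. Let
\[
k(z):=\frac{e^{-z/4t}-\one_{\{t\ge1\}}}{4\pi t},\qquad h(b):=b^2\int_B\int_Bk(b|x-y|^2)\,dx\,dy .
\]
The constant subtracted from the kernel does not affect $\D$, since $|P|=|B|$. Let $\Phi:\R\to\mathbb C$ be Lipschitz with $\Phi(x+2\pi)=\Phi(x)+2\pi$. Let $w$ be a small, complex, $2\pi$-periodic Lipschitz function with $\int w\,d\Phi=0$. Put
\[
a^2=\frac1{2\pi}\int\frac{d\Phi}{(1+w)^2},\qquad R=\frac1{a(1+w)},\qquad d^2=4\sin^2\frac{\Phi(x)-\Phi(y)}2,
\]
with $a$ near $1$, and $r_\alpha=\alpha R(x)+(1-\alpha)R(y)$. Define
\begin{align*}
\Gamma(x,y)&:=\int_0^1\int_0^1r_\alpha r_\beta\,k\big((r_\alpha-r_\beta)^2+r_\alpha r_\beta d^2\big)\,d\alpha\,d\beta,\\
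\D(\Phi,w)&:=-\frac1{2\pi}\int\big(h(R^2)-h(1)\big)\,d\Phi+\frac12\iint(R(x)-R(y))^2\,\Gamma(x,y)\,d\Phi(x)\,d\Phi(y),\\
Q(\Phi,w)&:=-\frac{h''(1)}\pi\int w^2\,d\Phi+\frac12\iint(w(x)-w(y))^2\,k(d^2)\,d\Phi(x)\,d\Phi(y).
\end{align*}
For real data with $\Phi$ increasing, $\D(\Phi,w)$ is the value of $\D$ on the set bounded by the curve $Re^{i\Phi}$. To see this, write the heat content in polar coordinates, and use that for a symmetric integrand
\[
2\int_0^R\int_0^{R'}=\int_0^R\int_0^R+\int_0^{R'}\int_0^{R'}-\int_{R'}^R\int_{R'}^R .
\]
We also set $[w]^2:=\sum_n\min\{1+n^2,K^2\}|\hat w_n|^2$.

\begin{lemma}\label{lem:exp}
If $\|\Phi'-1\|_\infty\le c$ and $\varepsilon:=\|w\|_\infty+\|w'\|_\infty^2\le c$, then
\[
|\D(\Phi,w)-Q(\Phi,w)|\le C\varepsilon\omega[w]^2 .
\]
\end{lemma}

\begin{proof}
Consider complex $b$ with $|b-1|\le1/2$. If $t\ge1$, then $h(b)=O(t^{-2})$. If $t<1$, then
\[
h(b)-\pi b=-b^2\int_B\int_{\R^2\setminus B}k(b|x-y|^2)\,dx\,dy=O(t^{1/2}).
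\]
By Cauchy's estimates, $|h''|+|h'''|\le C\omega$ near $1$. Moreover, $a=1+O(\|w\|_2^2)$, $\int(R^2-1)\,d\Phi=0$, and $R^2-1=-2w+O(|w|^2+\|w\|_2^2)$. By Taylor's formula, the single integrals in $\D$ and $Q$ differ by $O(\varepsilon\omega\|w\|_2^2)$.

Let $d_0=2|\sin((x-y)/2)|$. Then $d^2/d_0^2$ is close to $1$, and
\[
R(x)-R(y)=-(w(x)-w(y))(1+O(\varepsilon)),\qquad(r_\alpha-r_\beta)^2+r_\alpha r_\beta d^2=d^2(1+O(\varepsilon)).
\]
For $|z-d_0^2|\le d_0^2/2$ we have $|k(z)|+|zk'(z)|\le C\omega K^3e^{-K^2d_0^2/16}$. So the double integrals differ by at most
\[
C\varepsilon\omega\iint|w(x)-w(y)|^2K^3e^{-K^2d_0^2/16}\,dx\,dy .
\]
By Parseval's identity this is at most $C\varepsilon\omega[w]^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:comp}(ii)]
Take $\Phi(x)=x$. On real functions of mean zero, $Q(\Phi,\cdot)$ has Fourier multiplier
\[
\text{constant}-2\pi\int_{-\pi}^{\pi} k\big(4\sin^2\tfrac\theta2\big)\cos n\theta\,d\theta .
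\]
Lemma \ref{lem:exp}, applied to small translates of $B$, shows that it vanishes at $n=\pm1$. So it equals $\mu_n$, and $Q(\Phi,w)=Q(w)$. By \eqref{eq:nu} we have $w''\ge-2$, which implies $\|w'\|_\infty^2\le8\|w\|_\infty$. Finally, $\omega[w]^2\le CQ(w)$ by \eqref{eq:size}. Now apply Lemma \ref{lem:exp}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:comp}(iii)]
Let $\zeta$ be any pair of complex sequences with zero sum such that $\|\zeta\|\le\delta$, where $\delta$ is a small absolute constant. Let $\Phi(0)=0$ and $\Phi'=\ell_j$ on $[2\pi j/N,2\pi(j+1)/N]$. With $\Phi_j=\Phi(2\pi j/N)$, define on this interval
\[
\rho:=\frac{(1+\eta_j)\sin(\Phi_{j+1}-\Phi)+(1+\eta_{j+1})\sin(\Phi-\Phi_j)}{\sin(\Phi_{j+1}-\Phi_j)},
\qquad w_\zeta:=\frac{2\pi\rho}{\int\rho\,d\Phi}-1 .
\]
The function $\mathcal R(\zeta):=\D(\Phi,w_\zeta)-Q(\Phi,w_\zeta)$ is holomorphic. If $\zeta$ comes from $P$, a change of variable shows that $\mathcal R(\zeta)-\mathcal R(0)=\D(P)-\D(P_N)-X$. Also, $\mathcal R$ is invariant under cyclic shifts of $j$, and the shifts of any $\zeta$ sum to zero. So the differential of $\mathcal R$ at $0$ vanishes.

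Write $\rho=1+\bar\eta+e$, where $\bar\eta$ is the piecewise linear interpolant of the $\eta_j$. Then $|e|\le CN^{-2}$ and $|e'|\le CN^{-1}$, so $[e]^2\le CM^2N^{-4}$. The definition of $\|\zeta\|$ gives
\[
\|\bar\eta\|_\infty+\|\bar\eta'\|_2\le CN^{-3/2},\qquad\|\bar\eta'\|_\infty\le CN^{-1},\qquad\|\bar\eta\|_2\le CMN^{-5/2}.
\]
Hence $[\bar\eta]^2\le C\min\{K^2M^2N^{-5},N^{-3}\}\le CM^2N^{-4}$, where we use the first term if $K^2\le N$ and the second otherwise. The same bounds hold after normalisation, that is,
\[
[w_\zeta]^2\le CM^2N^{-4},\qquad\|w_\zeta\|_\infty+\|w_\zeta'\|_\infty^2\le CN^{-3/2}.
\]
Lemma \ref{lem:exp} gives $|\mathcal R|\le CN^{-3/2}Q_N$ on the ball $\|\zeta\|\le\delta$. Since $\mathcal R-\mathcal R(0)$ vanishes to second order at $0$, the Schwarz lemma on complex lines through $0$ gives (iii).
\end{proof}

\section{Proof of Theorem \ref{thm:frac}}

The remaining sections are independent of Sections 2--4. Put $q=s/2\in(0,1/2)$. For an open set $W$ and a bounded set $S\subset W$, define
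\[
E_\lambda(W,S):=\min_{u\in H^1(W)}\int_W\big(\lambda^{-1}|\nabla u|^2+(u-\one_S)^2\big),\qquad
\E(W,S):=\int_0^\infty\lambda^{q-1}E_\lambda(W,S)\,d\lambda .
\]
By the spectral theorem, $E_\lambda(W,S)=\lambda\int_0^\infty e^{-\lambda t}(|S|-H_{W,S}(t))\,dt$. So by \eqref{eq:per}, $\E(\R^2,P)$ is a fixed positive multiple of $\Per_s(P)$.

Our model is the reflecting wedge $W_\beta=\{0<x<y\tan\beta\}$, $0<\beta<\pi/2$, containing the right triangle $T=W_\beta\cap\{y<h\}$. By scaling, we can define $\Lambda(\beta)$, independently of $h$, by
\[
\E(W_\beta,T)=|T|^{1-q}\Lambda(\beta)^q .
\]
The minimisers for $P_N$ have the symmetries of $P_N$. Hence
\begin{equation}\label{eq:reg}
\E(\R^2,P_N)=|P|^{1-q}\big(2N\Lambda(\pi/N)\big)^q .
\end{equation}

A \emph{cell} is a pair $(W,S)$ which, in suitable Euclidean coordinates, has the form
\[
W=\{y>y_0,\ l(y)<x<r(y)\},\qquad S=W\cap\{y<0\}\ne\emptyset .
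\]
Here $l$ is convex, $r$ is concave, and both are piecewise linear. Their slopes for large $y$ are $\tan\gamma_-$ and $\tan\gamma_+$, where $-\pi/2<\gamma_-<\gamma_+<\pi/2$. We call $\alpha=\gamma_+-\gamma_-$ the \emph{opening}, and $W\cap\{y=0\}$ the \emph{base}. The opening is the angle of the recession cone of $W$.

\begin{prop}\label{prop:convex}
We have $\Lambda(0+)=0$ and $\Lambda''>0$ on $(0,\pi/2)$.
\end{prop}

\begin{prop}\label{prop:cell}
Every cell satisfies $\E(W,S)\ge|S|^{1-q}(2\Lambda(\alpha/2))^q$. If equality holds, then $\gamma_-=-\gamma_+$ and the base has length $2(|S|\tan(\alpha/2))^{1/2}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:frac}]
We extend the weighted cells of \cite{BBFloc} to the whole plane. Let $P$ have $n\le N$ sides. Let $e_i$ be their outer unit normals, and $d_i$ the signed distances from their lines, negative on $P$. For positive weights $p_i$ with sum $1$, set
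\[
W_i:=\{d_i/p_i>d_j/p_j\text{ for all }j\ne i\},\qquad S_i:=W_i\cap P=W_i\cap\{d_i<0\}.
\]
The $W_i$ partition the plane up to a null set, and so do their recession cones. The angles $\alpha_i\in[0,\pi)$ of these cones, and the areas $|S_i|>0$, are continuous in $p$. If $\alpha_i>0$, then $(W_i,S_i)$ is a cell whose base is the $i$-th side of $P$. With $\Lambda(0)=0$, put
\[
g_i(p):=\Lambda(\alpha_i/2)-N\Lambda(\pi/N)\,|S_i|/|P| .
\]
Jensen's inequality, with $N-n$ zero angles appended, gives $\sum g_i\ge0$. Equality holds only if $n=N$ and every $\alpha_i=2\pi/N$.

We claim that all the $g_i$ are non-negative for some $p$. Restrict $p$ to the simplex where every $p_j\ge\epsilon$. If $p_i=\epsilon$, then $|S_i|=O(\epsilon)$, while the recession cone of $W_i$ contains every $v$ with $v\cdot e_i\ge\max_j\{0,v\cdot e_j\}$. So, for small $\epsilon$, $p_i=\epsilon$ implies $g_i>0$. If the claim failed, the negative parts $g_i^-$ would define a continuous map $p\mapsto p'$ of the simplex by
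\[
p'_{i+1}=\epsilon+(1-n\epsilon)\,g_i^-(p)\Big/\sum_jg_j^-(p),
\]
with indices modulo $n$. By Brouwer's theorem it has a fixed point. There, $g_i\ge0$ implies $p_{i+1}=\epsilon$, and hence $g_{i+1}>0$. Since some $g_i\ge0$, all of them are, which is a contradiction.

Fix $p$ as in the claim, so that every $\alpha_i>0$. Restricting test functions to the cells, and using Proposition \ref{prop:cell} and \eqref{eq:reg}, we obtain
\[
\E(\R^2,P)\ge\sum_i\E(W_i,S_i)\ge\sum_i|S_i|^{1-q}\big(2\Lambda(\alpha_i/2)\big)^q\ge\E(\R^2,P_N).
\]
If equality holds, then every $g_i=0$. So $n=N$, and the cells have equal openings and equal areas $|S_i|$. By Proposition \ref{prop:cell}, the sides of $P$ have equal lengths and their normals bisect the recession cones. Thus $P$ is regular.
\end{proof}

\section{Model computations in a reflecting wedge}

We first introduce three constants. For $a,k,\ell>0$, let
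\[
\mathcal C_{a,k}(\ell):=\int_0^\infty\lambda^{q-1}\min_v\Big\{\int_{-\ell}^0\Big(\frac a\lambda v'^2+(v-1)^2\Big)+k\int_0^\infty\Big(\frac1\lambda v'^2+v^2\Big)\Big\}\,d\lambda,
\]
where $v\in H^1(-\ell,\infty)$. This is homogeneous of degree $1-2q$ in $\ell$. With $B$ the unit disc, set
\[
F_0:=\frac{\E(\R^2,B)}{2\pi},\qquad F_\infty:=\int_0^1\mathcal C_{1,1}(\ell)\,d\ell,\qquad F_*:=\int_0^1\mathcal C_{2,3/2}(\ell)\,d\ell .
\]
In Appendix A we show that
\begin{equation}\label{eq:const}
(F_\infty/F_0)^{1/q}>4/9,\qquad F_*>F_0 .
\end{equation}

Let $V=\{0<x<y\}$ and $T_0=V\cap\{y<1\}$. For $a,b>0$, define
\[
e(a,b):=\min_{u\in H^1(V)}\int_V\big(au_x^2+bu_y^2+(u-\one_{T_0})^2\big),\qquad
F(a,b):=\int_0^\infty\lambda^{q-1}e(a/\lambda,b/\lambda)\,d\lambda .
\]
Then $F$ is homogeneous of degree $q$. If $T$ has height $h$ and base $L=h\tan\beta$, a linear change of variables gives
\begin{equation}\label{eq:scale}
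\E(W_\beta,T)=Lh^{1-2q}F(1/\tau,1),\qquad\tau:=\tan^2\beta .
\end{equation}
So $\Lambda(\beta)$ is a constant multiple of $F(1/\tau,1)^{1/q}\tan\beta$. We have the bounds
\begin{equation}\label{eq:bounds}
\max\{F_\infty,\ (1+\tau/3)^{-q}F_0\}\le F(1/\tau,1)\le F_0 .
\end{equation}
Indeed, test functions depending only on $y$ give the radial problem for $B$, and hence the upper bound. Discarding $u_x^2$ gives the lower bound $F_\infty$. For the other lower bound, replace $u$ by $\bar u(y)=\int_0^1u(\xi y,y)\,d\xi$, and use
\[
\bar u'^2=\Big(\int_0^1(\xi u_x+u_y)\,d\xi\Big)^2\le\Big(1+\frac\tau3\Big)\int_0^1\Big(\frac{u_x^2}\tau+u_y^2\Big)\,d\xi .
\]

These bounds alone will imply convexity, because of the following representation. Analytic continuation in the conductivities is a familiar device for composite media, see \cite{GP}.

\begin{lemma}\label{lem:stieltjes}
There is a probability measure $\sigma$ on $[0,\infty)$, with $\sigma(\{0\})\ge4/9$ and $\int c\,d\sigma(c)\le1/3$, such that
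\[
\Big(\frac{F(1/\tau,1)}{F_0}\Big)^{1/q}=\int\frac{d\sigma(c)}{1+c\tau},\qquad\tau>0 .
\]
\end{lemma}

\begin{proof}
Let $a,b$ be complex numbers such that $a$, $b$ and $1$ lie in an open half-plane bounded by a line through $0$. By the Lax--Milgram theorem, the weak Euler--Lagrange equation has a unique solution $u\in H^1(V)$, which is holomorphic in $(a,b)$. We extend $e$ by $e(a,b)=|T_0|-\int_{T_0}u$. For every $v\in H^1(V)$,
\[
e(a,b)=\int_V\big(au_x\bar v_x+bu_y\bar v_y+(u-\one_{T_0})(\bar v-\one_{T_0})\big).
\]
Taking $v=u$ shows that $e(a,b)$ is a non-zero element of the convex cone generated by $a,b,1$. It also shows that $|e(a,b)|$ is comparable to $\int_V(|a||u_x|^2+|b||u_y|^2+|u-\one_{T_0}|^2)$. Taking for $v$ the minimiser for $(|a|,|b|)$ then gives $|e(a,b)|\le Ce(|a|,|b|)$, where $C$ depends only on the angle of the cone. So $F$ extends holomorphically, with non-zero values in the same cone.

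Now let $\theta=\arg a\in(0,\pi)$. Then $\arg F(a,1)\in[0,\theta]$ and $\arg F(1,1/a)\in[-\theta,0]$. By analytic continuation, $F(a,1)=a^qF(1,1/a)$. Hence $\arg F(a,1)\in[0,q\theta]$. Thus $(F(a,1)/F_0)^{1/q}$ is holomorphic off $(-\infty,0]$, is positive on $(0,\infty)$, and has non-negative imaginary part in the upper half-plane. By \cite[Thm.~6.2]{SSV}, any such function has the form $c_0a+\int_{[0,\infty)}\frac a{a+c}\,d\sigma(c)$, with $c_0\ge0$ and $\sigma$ a positive measure.

Put $a=1/\tau$ and use \eqref{eq:bounds}. Letting $\tau\downarrow0$ shows that $c_0=0$, and that $\sigma$ has mass $1$ and mean at most $1/3$. Letting $\tau\to\infty$ and using \eqref{eq:const} gives the atom at $0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:convex}]
By \eqref{eq:bounds}, $\Lambda(0+)=0$. Differentiation gives
\[
\frac{d^2}{d\beta^2}\,\frac{\tan\beta}{1+c\tau}=2(1+\tau)\tan\beta\;\varphi(c),\qquad
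\varphi(c):=\frac{1-3c(1+\tau)+c^2\tau}{(1+c\tau)^3}.
\]
Write $\sigma=\frac49\delta_0+\frac59\sigma_1$, where $\sigma_1$ is a probability measure of mean at most $3/5$. Since $\varphi(0)=1$, it suffices to show that $\int\varphi\,d\sigma_1>-4/5$.

Put $y=1+c\tau$, $A=5+3\tau$ and $p(y)=y^2-2Ay+12(1+\tau)$. Then
\[
\varphi'(c)=-y^{-4}p(y),\qquad\varphi''(c)=2\tau y^{-5}\big(2p(y)+y(A-y)\big).
\]
Since $p(1)>0>p(A)$, the smaller root $1+c_1\tau$ of $p$ lies in $(1,A)$. So $\varphi$ is decreasing and convex on $[0,c_1]$. Beyond $c_1$ it increases, and then decreases to $0$. As $\varphi(1/3)<0$, its minimum is at $c_1$. Hence $\varphi(\min\{c,c_1\})$ is a convex, non-increasing minorant of $\varphi$, and Jensen's inequality gives $\int\varphi\,d\sigma_1\ge\min_{[0,3/5]}\varphi$. Finally, with $x=c\tau$,
\[
(1+x)^3\big(\varphi(c)+\tfrac45\big)=\big(\tfrac35-c\big)(3-x)+\tfrac45x^2(3+x),
\]
and this is positive for $0\le c\le3/5$.
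\end{proof}

\section{Comparisons with the reflecting wedge}

Call a cell \emph{monotone} if every edge of $W$ is parallel to a vector with non-negative coordinates. The model $(W_\beta,T)$ is monotone. We write $z_-=\max\{-z,0\}$. The next proof adapts Rohleder's argument \cite{R} for Neumann eigenfunctions.

\begin{lemma}\label{lem:mono}
In a monotone cell, the minimiser $u$ for $E_\lambda(W,S)$ satisfies $u_x\le0$ and $u_y\le0$. Moreover,
\[
E_\lambda(W,S)=\min_{v\in H^1(W)}\int_W\Big(\lambda^{-1}\big((v_x)_-^2+(v_y)_-^2\big)+(v-\one_S)^2\Big).
\]
\end{lemma}

\begin{proof}
Since $W$ is convex, $u\in H^2(W)$, by \cite[Thm.~3.2.1.3]{G} and a partition of unity. So $Z=-\nabla u$ is an $H^1$ vector field tangent to $\partial W$. Any two such fields satisfy
\[
\int_W\nabla Z:\nabla Z'=\int_W(\operatorname{div}Z\operatorname{div}Z'+\operatorname{curl}Z\operatorname{curl}Z').
\]
Indeed, the boundary terms vanish along straight edges, and fields vanishing near the vertices and near infinity are dense. Testing the equation $\lambda^{-1}\operatorname{div}Z+u=\one_S$ against $\operatorname{div}Z'$ now shows that $Z$ is the unique minimiser, among tangent fields, of
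\[
\int_W\big(\lambda^{-1}|\nabla Z|^2+|Z|^2\big)-2\int_{W\cap\{y=0\}}Z_2\,dx .
\]
As the cell is monotone, $(|Z_1|,|Z_2|)$ is also tangent, and it gives no larger value. So $Z_1,Z_2\ge0$.

The functional in the statement is convex. At $u$ it has the same value and the same derivative as the original functional, so $u$ minimises it.
\end{proof}

\begin{lemma}\label{lem:straight}
Let $(W,S)$ be a cell with $\gamma_-\ge0$. There is a cell $(W^*,S^*)$ with $l\equiv0$, with the same opening and with $|S^*|=|S|$, such that $\E(W^*,S^*)\le\E(W,S)$. If $\gamma_-=0$, the two bases have the same length.
\end{lemma}

\begin{proof}
Let $k=\tan\gamma_-$, so that $l'\le k$ and $r'>0$. Translate the horizontal sections of $W$ to form
\[
W^*=\{y>y_0,\ ky<x<ky+r(y)-l(y)\},\qquad S_0=W^*\cap\{y<0\}.
\]
This is a monotone cell with the same $\gamma_\pm$. In computing $E_\lambda(W,S)$ it suffices to use Lipschitz functions $u$ of bounded support with $0\le u\le1$. Let $u^*(\cdot,y)$ be the non-increasing rearrangement of $u(\cdot,y)$, placed on the section of $W^*$. Then $u^*$ is Lipschitz, the zeroth order term of the energy is unchanged, and $\int(u^*_x)^2\le\int u_x^2$.

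To treat $u_y^*$, fix $y$ and $\delta>0$. On $(l(y),r(y))$, let $g$ equal $u(\cdot,y+\delta)$ where this is defined, and $1$ elsewhere. The latter set has length at most $k\delta$. So the rearrangement $g^*$, placed on the section of $W^*$ at height $y$, is at most $u^*(\cdot,y+\delta)$ where both are defined. Rearrangement does not increase the $L^2$ norm of the positive part of a difference \cite[Thm.~3.5]{LL}. Hence
\[
\int\big(u^*(x,y)-u^*(x,y+\delta)\big)_+^2\,dx\le\int\big(u(x,y)-g(x)\big)_+^2\,dx\le\int\big(u(x,y)-u(x,y+\delta)\big)^2\,dx,
\]
each integral being taken where its integrand is defined. Dividing by $\delta^2$ and letting $\delta\downarrow0$ gives $\int(u_y^*)_-^2\le\int u_y^2$. By Lemma \ref{lem:mono}, $E_\lambda(W^*,S_0)\le E_\lambda(W,S)$.

Next we rotate the base. For $0\le\theta\le\gamma_-$, let $S_\theta=W^*\cap\{x\sin\theta+y\cos\theta<h_\theta\}$, where $h_\theta$ is chosen so that $|S_\theta|=|S|$. In the rotated coordinates, $(W^*,S_\theta)$ is a monotone cell. Its minimiser $u_\theta$ depends continuously on $\theta$ in $H^2$, and hence uniformly. By symmetry of the resolvent,
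\[
E_\lambda(W^*,S_{\theta'})-E_\lambda(W^*,S_\theta)=-\int_{W^*}(u_{\theta'}+u_\theta)(\one_{S_{\theta'}}-\one_{S_\theta}).
\]
Let $\xi=x\cos\theta-y\sin\theta$, and let $\xi_0$ be its value at the midpoint of the base. The base moves with outward normal velocity $\xi_0-\xi$. So
\[
\frac d{d\theta}E_\lambda(W^*,S_\theta)=2\int_{\rm base}(\xi-\xi_0)\,u_\theta\,d\xi\le0,
\]
because $u_\theta$ is non-increasing in $\xi$ by Lemma \ref{lem:mono}. Take $S^*=S_{\gamma_-}$.
\end{proof}

\begin{lemma}\label{lem:half}
A cell with $l\equiv0$ and opening $\beta$ satisfies $\E(W,S)\ge|S|^{1-q}\Lambda(\beta)^q$. If equality holds, its base has length $L:=(2|S|\tan\beta)^{1/2}$.
\end{lemma}

\begin{proof}
Write $W=\{x>0,\ y>-\ell(x)\}$, where $\ell$ is concave and $-\cot\beta\le\ell'\le0$. Let $L'$ be the length of the base. Put $\ell_0(x)=(L-x)\cot\beta$ and $h=\ell_0(0)$. Then $W_0=\{x>0,\ y>-\ell_0(x)\}$ is a translate of $W_\beta$, and $T=W_0\cap\{y<0\}$ has area $|S|$.

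Define $g:[0,L]\to[0,L']$ by $\int_{g(x)}^{L'}\ell=\int_x^L\ell_0$, and set $\kappa:=1/g'=(\ell\circ g)/\ell_0$. Then
\[
\kappa(x)^2=\tan\beta\int_{g(x)}^{L'}\ell\,|\ell'|\Big/\int_{g(x)}^{L'}\ell .
\]
So $\kappa$ is non-decreasing and $0<\kappa\le1$. It is Lipschitz on $[0,L]$, being constant near $L$. For $x>L$, put $g(x)=L'+x-L$ and $\kappa(x)=1$.

Let $u$ be the minimiser for $E_\lambda(W,S)$. Define $v\in H^1(W_0)$ by
\[
v(x,y)=u(g(x),\kappa(x)y)\quad(y<0),\qquad v(x,y)=u(g(x),y)\quad(y>0).
\]
The first map takes $T$ onto $S$ and preserves area. The second takes $W_0\setminus T$ injectively into $W\setminus S$, with Jacobian $1/\kappa$. On $T$, Lemma \ref{lem:mono} gives $v_x=u_x/\kappa+\kappa'yu_y\ge u_x/\kappa$. Hence
\[
E_\lambda(W,S)\ge\int_T\Big(\frac{\kappa^2(v_x)_-^2+\kappa^{-2}v_y^2}\lambda+(v-1)^2\Big)
+\int_{W_0\setminus T}\Big(\frac{\kappa v_x^2+\kappa^{-1}v_y^2}\lambda+\frac{v^2}\kappa\Big).
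\]
We have $\kappa\ge\kappa^2$, $\kappa^{-2}\ge\kappa^2+2(1-\kappa^2)$ and $\kappa^{-1}\ge\kappa^2+\frac32(1-\kappa^2)$. So the integrand is at least $\kappa^2\mathcal A+(1-\kappa^2)\mathcal B$. Here $\mathcal A$ is the integrand of Lemma \ref{lem:mono} for $(W_0,T)$, and $\mathcal B$ is the integrand defining $\mathcal C_{2,3/2}$ on each vertical line.

For $0<\vartheta<1$, the set $\{\kappa^2>\vartheta\}$ is a half-line starting at $(1-\varrho_\vartheta)L$, for some $\varrho_\vartheta\in[0,1]$. Our lower bound is the average over $\vartheta$ of the integral of $\mathcal A$ to the right of this point plus the integral of $\mathcal B$ to its left. The part on the right is a copy of $(W_0,T)$ scaled by $\varrho_\vartheta$. Apply Lemma \ref{lem:mono} there, minimise on each vertical line on the left, and integrate in $\lambda$. This gives
\[
\E(W,S)\ge\int_0^1\Big(\varrho_\vartheta^{2-2q}\,\E(W_0,T)+\big(1-\varrho_\vartheta^{2-2q}\big)Lh^{1-2q}F_*\Big)\,d\vartheta .
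\]
By \eqref{eq:const}, \eqref{eq:scale} and \eqref{eq:bounds}, $Lh^{1-2q}F_*>\E(W_0,T)$. So $\E(W,S)\ge\E(W_0,T)$. Equality forces $\kappa\equiv1$, and hence $L'=L$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cell}]
If $\gamma_-\ge0$, Lemmas \ref{lem:straight} and \ref{lem:half} give $\E(W,S)\ge|S|^{1-q}\Lambda(\alpha)^q$. By Proposition \ref{prop:convex}, $\Lambda(\alpha)>2\Lambda(\alpha/2)$, so the required inequality is strict. The case $\gamma_+\le0$ follows by reflection.

If $\gamma_-<0<\gamma_+$, cut $W$ by the vertical line that divides the area of $S$ in the ratio $\Lambda(|\gamma_-|):\Lambda(\gamma_+)$. The two lemmas apply to the right piece and to the reflection of the left piece. Hence
\[
\E(W,S)\ge|S|^{1-q}\big(\Lambda(|\gamma_-|)+\Lambda(\gamma_+)\big)^q\ge|S|^{1-q}\big(2\Lambda(\alpha/2)\big)^q .
\]
Equality requires $|\gamma_-|=\gamma_+$. Lemma \ref{lem:half} then determines the lengths of both parts of the base.
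\end{proof}

\appendix
\section{Evaluation of the constants}

We prove \eqref{eq:const}. Plancherel's theorem and formula 6.574.2 in \cite{GR} give
\[
F_0=\frac\pi{\sin\pi q}\int_0^\infty J_1(r)^2r^{2q-1}\,dr=\frac{\Gamma(q)\Gamma(1+q)\Gamma(\frac12-q)}{2\sqrt\pi\,\Gamma(2-q)} .
\]
With $\lambda=an^2$, the minimum in the definition of $\mathcal C_{a,k}(1)$ is $n^{-1}(\coth n+\sqrt a/k)^{-1}$. Put $z=(1-e^{-2n})/2$ and $\epsilon=1-\sqrt a/k$. The minimum equals $n^{-1}z/(1-\epsilon z)$, so for $0\le\epsilon<1$,
\[
\mathcal C_{a,k}(1)=2a^q\sum_{j\ge1}\epsilon^{j-1}Z_j,\qquad Z_j:=\int_0^\infty n^{2q-2}z^j\,dn .
\]
Here $Z_1=4^{-q}\Gamma(2q)/(1-2q)$ and $Z_2=(1-4^{-q})Z_1$. Thus $F_\infty=Z_1/(1-q)$, and the duplication formula gives
\[
\chi(q):=\log\frac{F_\infty}{F_0}=\log\frac{\Gamma(\frac12+q)\Gamma(1-q)}{2\Gamma(\frac32-q)\Gamma(1+q)} .
\]
We have $\chi(0)=0$ and $\chi'(0)=2-4\log2$. Let $\psi_1(x)=\sum_{j\ge0}(x+j)^{-2}$. For $0<x\le1$, comparing first terms gives $\psi_1(x)-\psi_1(x+\frac12)\ge\frac59$. Hence
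\[
\chi''(q)=\psi_1(\tfrac12+q)-\psi_1(1+q)+\psi_1(1-q)-\psi_1(\tfrac32-q)>1 .
\]
Therefore $(F_\infty/F_0)^{1/q}\ge e^{\chi'(0)}=e^2/16>4/9$.

For $F_*$ we have $\epsilon=1-2\sqrt2/3>0.0571$. The ratio $Z_3/Z_2$ is the mean of the increasing function $z$ against the weight $n^{2q-2}z^2$, so it increases with $q$. At $q=0$ it equals $\frac34\log\frac43\big/\log2>0.3$. Thus $\epsilon Z_2+\epsilon^2Z_3\ge0.058\,Z_2$, and
\[
\log\frac{F_*}{F_0}\ge\chi(q)+q\log2+\log\big(1+0.058(1-4^{-q})\big).
\]
The second derivative of the last term exceeds $-0.12$, so the right-hand side is convex. It vanishes at $q=0$. Its derivative there is $2-2.884\log2$, which is positive because $\log2<0.6932$. Hence $F_*>F_0$ for all $0<q<1/2$.

\end{document}
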